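\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf\Large Every large-dimensional convex body is close to one\\
with covering density $(1/2+o(1))\,n\ln n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dumer [\emph{Discrete Comput.\ Geom.}\ \textbf{38}, 2007] covered $\R^n$ by unit balls with density $(1/2+o(1))n\ln n$. Bukh, Gao, Liu, Pikhurko and Sun showed that random translates of a convex body never do better, whichever body is used. This leaves open how much can be gained by choosing the translates carefully.

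We prove that, after a vanishingly small perturbation of the body, nothing is gained. Every convex body $K\subseteq\R^n$ is within Banach--Mazur distance $1+o(1)$ of a convex body whose minimum covering density, over \emph{all} arrangements of translates, is $(1/2+o(1))n\ln n$. A lower bound of order $n\ln n$ holds already at distance $1+n^{-1/200}$. Previously, lower bounds of this order were known only for special bodies, and with an unspecified constant.

The constant $1/2$ is best possible, since Dumer's bound extends to all bodies close to the ball. Also, we show that removing an arbitrarily small fixed fraction of the volume of the ball can force density of order $n\ln n$. The case of the ball itself remains open.
\end{abstract}

\section{Introduction}\label{SEC:intro}

By a theorem of Rogers~\cite{Rog57}, translates of any convex body in $\R^n$ can cover the space with density at most $(1+o(1))n\ln n$. For the Euclidean ball, Dumer~\cite{Dum07} halved this bound, whereas the lower bound of Coxeter, Few and Rogers~\cite{CFR59} is only linear in $n$. Both upper bounds use random translates, and the central question is whether some other arrangement does substantially better.

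Bukh, Gao, Liu, Pikhurko and Sun~\cite{BGLPS} proved that, for every convex body, periodic Poisson translates of density $(1/2-\delta)n\ln n$ fail to cover with high probability. The first superlinear bounds for non-random coverings appeared very recently. Li and Liu~\cite{LL26} constructed a body whose lattice coverings have density at least $cn\ln n$, and a preprint of OpenAI~\cite{OAI26} obtained such a bound for all translative coverings. In both works the body is cut out of a ball by slabs, and $c>0$ is a small unspecified constant.

Our main result, Theorem~\ref{THM:main}, says that the barrier $(1/2+o(1))n\ln n$ from~\cite{BGLPS} is the true covering density of a small perturbation of \emph{any} given convex body. Theorem~\ref{THM:upper} shows that no larger constant is possible near the ball. Theorem~\ref{THM:volume} shows that, for the ball, the perturbation can also be made small in volume.

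Here are the precise statements. We write $\|\cdot\|$ for the Euclidean norm, $B$ for the closed unit ball in $\R^n$, and $\vol(\cdot)$ for the Lebesgue measure. The \emph{covering density} of a convex body $K\subseteq\R^n$ is the affine invariant
\[
\vartheta(K)\coloneqq\inf_{P}\ \limsup_{s\to\infty}\frac{|P\cap[-s,s]^n|}{(2s)^n}\,\vol(K),
\]
where $P$ ranges over all locally finite sets with $P+K=\R^n$. Asymptotic notation refers to $n\to\infty$ and is uniform in all other parameters.

\begin{theorem}\label{THM:main}
Let $n$ be sufficiently large and let $n^{-1/200}\le\eta\le1/2$. For every convex body $K\subseteq\R^n$ with centroid at the origin, there is a convex body $K'$ such that $K\subseteq K'\subseteq(1+\eta)K$ and
\[
\frac{n\ln n}{2}-40\,n\ln\frac1\eta-O(n\ln\ln n)\ \le\ \vartheta(K')\ \le\ \Big(\frac12+o(1)\Big)n\ln n+2n\ln\frac1\eta .
\]
In particular, if $\eta=n^{-o(1)}$ then $\vartheta(K')=(1/2+o(1))\,n\ln n$.
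\end{theorem}

The upper bound is obtained from Poisson translates. Thus, when $\eta=n^{-o(1)}$, the random method is asymptotically optimal for $K'$.

\begin{theorem}\label{THM:upper}
If a convex body $K\subseteq\R^n$ satisfies $B\subseteq K\subseteq\Delta B$, then
\[
\vartheta(K)\le(1+o(1))\,n\ln(\Delta\sqrt n).
\]
\end{theorem}

Together, the two theorems show that the supremum of $\vartheta(K)$ over all $K$ with $B\subseteq K\subseteq(1+\eta)B$ is $(1/2+o(1))n\ln n$ whenever $n^{-o(1)}\le\eta\le n^{o(1)}$. So Dumer's constant cannot be improved by any argument that tolerates such a perturbation of the ball.

\begin{theorem}\label{THM:volume}
Let $n$ be sufficiently large and let $1/\ln n\le\delta\le1/2$. There is a convex body $K'$ such that $(1-o(1))B\subseteq K'\subseteq B$,
\[
\vol(K')\ge(1-2\delta)\vol(B)\quad\text{and}\quad
\vartheta(K')\ge\frac{1-\delta-o(1)}{2\ln(1/\delta)}\,n\ln n .
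\]
\end{theorem}

\begin{remark}
These results give no new lower bound on $\vartheta(B)$ itself. A perturbation is unavoidable in Theorem~\ref{THM:main}, since $K$ may be a cube. We do not claim that $K'$ is centrally symmetric when $K$ is.
\end{remark}

Our lower bound builds on two earlier ideas. Cutting a body by a Poisson family of constraints is due to Li and Liu~\cite{LL26}. Restricting an arbitrary covering to a window, rounding its centres and taking a union bound over the resulting patterns is due to~\cite{OAI26}. Three further ingredients are needed here. First, we use curved cuts, based on the Poisson representation of max-stable processes~\cite{dH84}. They apply to any body and keep almost every point with the same probability. Second, a change of measure (Lemma~\ref{LEM:hit}) finds uncovered points without losing a constant factor. Third, as $\eta\to0$ there are too few cuts for our argument to afford a union bound over all translates that meet a window. We include only the translates that meet it in a typical way, and show that these involve far more independent cuts than there are translates (Claim~\ref{CL:sum}).

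Theorem~\ref{THM:upper} is proved in Section~\ref{SEC:upper}, and Theorems~\ref{THM:main} and~\ref{THM:volume} in Section~\ref{SEC:lower}. Throughout, $n$ is sufficiently large.

\section{Proof of Theorem~\ref{THM:upper}}\label{SEC:upper}

The following lemma adapts Dumer's argument with two nets~\cite{Dum07}, in the form given in~\cite{BGLPS}, to general bodies.

\begin{lemma}\label{LEM:upper}
Let $K\subseteq\R^n$ be a convex body, let $s>0$, and let $v$ be uniform in $sB$. If $\E\vol(K\setminus(K+v))\le\vol(K)/(2\ln n)$, then
\[
\vartheta(K)\le(1+o(1))\max\Big\{\frac{n\ln n}{2},\ \ln\frac{\vol(K)}{\vol(sB)}\Big\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEM:upper}]
The set $W\coloneqq\{v\colon\vol(K\setminus(K+v))\le\vol(K)/\ln n\}\subseteq K-K$ is symmetric, and it is convex by the Brunn--Minkowski inequality. Markov's inequality gives $\vol(W)\ge\vol(sB)/2$. By averaging, we may translate $K$ so that $K_0\coloneqq K\cap(-K)$ has volume at least $2^{-n}\vol(K)$. By the Minkowski--Hlawka theorem and the Rogers--Shephard inequality (see~\cite{Rog64}), $K-K$ has a packing lattice $\Lambda$ whose torus $\mathbb T\coloneqq\R^n/\Lambda$ has volume at most $9^n\vol(K)$.

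Maximal packings of $\mathbb T$ by translates of $W/2$ and of $n^{-2}K_0/2$ give sets $\mathcal N_1,\mathcal N_2$ with $\mathcal N_1+W=\mathcal N_2+n^{-2}K_0=\mathbb T$ and
\[
\ln|\mathcal N_1|\le\ln\frac{\vol(K)}{\vol(sB)}+O(n),\qquad \ln|\mathcal N_2|\le3n\ln n .
\]
Put $\beta\coloneqq(\ln\ln n)^{-1/2}$ and $\theta\coloneqq(1+2\beta\ln(\me/\beta))\max\{\frac12n\ln n,\ \ln|\mathcal N_1|\}$. Let $X$ be a Poisson process on $\mathbb T$ with intensity $\theta/\vol(K)$.

By the standard Poisson tail bounds, $|X\cap(x-K)|<\beta\theta$ has probability at most $\exp(-\theta(1-\beta\ln(\me/\beta)))=o(1/|\mathcal N_1|)$ for each $x\in\mathcal N_1$. For each $z\in\mathcal N_2$, choose $x\in\mathcal N_1$ with $z\in x+W$. The set $(x-K)\setminus(z-K)$ contains at least $\beta\theta$ points of $X$ with probability at most $(\me/(\beta\ln n))^{\beta\theta}=o(1/|\mathcal N_2|)$.

So with high probability $\mathcal N_2\subseteq X+K$, whence $X+(1+n^{-2})K=\mathbb T$, and $|X|\le(1+o(1))\theta\vol(\mathbb T)/\vol(K)$. The periodic extension of $X$ proves the lemma.
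\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:upper}]
Since $B\subseteq K$, the surface area of $K$ is at most $n\vol(K)$. The volume of $K\setminus(K+v)$ is at most $\|v\|$ times the $(n-1)$-volume of the projection of $K$ along $v$. By Cauchy's formula, the latter is at most $\sqrt n\,\vol(K)/2$ on average over directions. Now apply Lemma~\ref{LEM:upper} with $s\coloneqq1/(\sqrt n\ln n)$.
\end{proof}

\section{Proofs of Theorems~\ref{THM:main} and~\ref{THM:volume}}\label{SEC:lower}

Let $G$ denote a standard Gaussian vector in $\R^n$. We write $\|\cdot\|_K$ for the gauge of $K$ and $h_K$ for its support function. We call $K$ \emph{isotropic} if the uniform distribution on $K$ has mean $0$ and identity covariance. We need four known results.

\begin{theorem}\label{THM:tools}
There are absolute constants $c_0,C_0>0$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
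\item\label{T:MM} \textup{(Kannan, Lov\'asz and Simonovits~\cite{KLS95}; Bizeul and Klartag~\cite{BK25}; Milman~\cite{Mil15}.)} Every isotropic convex body $K$ satisfies
\[
B\subseteq K\subseteq(n+1)B,\qquad\E\|G\|_K\le C_0\ln n,\qquad\E h_K(G)\le C_0\,n\ln^2n .
\]
\item\label{T:Tal} \textup{(Talagrand~\cite{Tal87}; see \cite[Sections 8.5--8.6]{Ver18}.)} Suppose that a random vector $X$ is \emph{subgaussian}, meaning that $\E\me^{\ip vX}\le\me^{\|v\|^2/2}$ for all $v$. Then every norm $N\le2\|\cdot\|$ satisfies $\PP[N(X)>C_0(\E N(G)+t)]\le2\me^{-t^2}$ for all $t\ge0$.
\item\label{T:BE} \textup{(Bakry--\'Emery, Herbst; see~\cite{Led01}.)} If $X$ has density proportional to $\me^{-\psi(x)-\|x\|^2/2}$ with $\psi$ convex, then $\E\me^{f(X)-\E f(X)}\le\me^{t^2/2}$ for every $t$-Lipschitz function $f$.
\item\label{T:BM} \textup{(Bobkov and Madiman~\cite{BM11}.)} If $X$ has a log-concave density $f$ on $\R^n$, then $\PP[\,|\ln f(X)-\E\ln f(X)|\ge t\,]\le3\me^{-c_0t^2/n}$ for $0\le t\le n$.
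\end{enumerate}
\end{theorem}

Fix $K$ and $\eta$ as in Theorem~\ref{THM:main}. After a linear map, $K$ is isotropic. Put
\[
L\coloneqq\ln^3n,\qquad T\coloneqq L^3,\qquad\varepsilon\coloneqq\eta/L^6,
\]
so that $n^{-1/150}\le\varepsilon\le L^{-6}$. Define a norm and a symmetric convex body by
\[
N(a)\coloneqq\max\Big\{\|a\|_K,\ \|-a\|_K,\ \frac{h_K(a)}n,\ \frac{h_K(-a)}n,\ \frac{\|a\|}{\sqrt n}\Big\},\qquad D\coloneqq\{a\colon N(a)\le\varepsilon L\}.
\]
By Theorem~\ref{THM:tools}\ref{T:MM} and~\ref{T:Tal}, we have $N\le2\|\cdot\|$ and
\begin{equation}\label{eq:subg}
\PP[N(X)>L/2]\le n^{-100}\quad\text{for every subgaussian }X.
\end{equation}

We first replace $K$ by a level set of a smooth function. Let
\begin{align*}
V(z)&\coloneqq\max_{u\colon h_K(u)\le n}\Big(\ip uz-\frac{\varepsilon^2\|u\|^2}2\Big)=\min_{y}\Big(n\|y\|_K+\frac{\|z-y\|^2}{2\varepsilon^2}\Big),\\
q(z)&\coloneqq\max_{a\in D}\Big(\ip az-\frac{\|a\|^2}{2\varepsilon^2}\Big).
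\end{align*}
These are Moreau envelopes. They are convex and non-negative, vanish at $0$, and have gradients that are $\varepsilon^{-2}$-Lipschitz and $\varepsilon^2$-Lipschitz respectively. We have $\nabla q\in D$, and $q(z)=\varepsilon^2\|z\|^2/2$ whenever $\varepsilon^2z\in D$. The minimum defining $V$ is attained at $y=z-\varepsilon^2\nabla V(z)$, so
\begin{equation}\label{eq:V}
n\|z-\varepsilon^2\nabla V(z)\|_K\le V(z)\le n\|z\|_K\quad\text{and}\quad V(z)\le\ip{\nabla V(z)}z\le2V(z).
\end{equation}
Taking $u=z/(2\|z\|)$ and $u=\pm a/(2\varepsilon L)$ in the maximum gives
\begin{equation}\label{eq:lin}
\|z\|\le2V(z)+1\quad\text{and}\quad|\ip az|\le2\varepsilon L\,(V(z)+n)\quad\text{for }a\in2D.
\end{equation}

Choose $z_0$ to maximise $\int\exp(-V(z)-T\varepsilon^2\|z-z_0\|^2/2)\,\dd z$, and let $\mu_0$ be the probability measure with density proportional to this integrand. By maximality, $\mu_0$ has mean $z_0$. For $Z\sim\mu_0$, integration by parts now gives $\E\nabla V(Z)=0$ and $\E\ip{\nabla V(Z)}{Z-z_0}\le n$. Hence $V(z_0)\le\E V(Z)\le\E\ip{\nabla V(Z)}Z\le n$, and~\eqref{eq:lin} yields
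\begin{equation}\label{eq:small}
T\,|\ip a{z-z_0}|\le\frac{2\eta}{L^2}\,(V(z)+3n)\quad\text{for all }a\in2D\text{ and }z\in\R^n.
\end{equation}
Define
\[
U(z)\coloneqq V(z)+Tq(z-z_0).
\]
The gradient of $U$ is $2\varepsilon^{-2}$-Lipschitz, so
\begin{equation}\label{eq:smooth}
U(z+v)\le U(z)+\ip{\nabla U(z)}v+\varepsilon^{-2}\|v\|^2 .
\end{equation}
Let $c$ maximise the function $t\mapsto\me^{-t}\vol\{U\le t\}$, and put $H\coloneqq\{U\le c\}$. Then
\begin{equation}\label{eq:level}
\vol\{U\le c+t\}\le\me^t\vol(H)\quad\text{for all }t\in\R .
\end{equation}
Let $I\coloneqq\int\me^{c-U}$, and let $\mu$ be the probability measure with density $\me^{c-U}/I$. Finally, put $K^\pm\coloneqq(1\pm\eta/3)\frac cnK$ and define the set of \emph{regular} points by
\[
R\coloneqq\{z\in H\cap K^+\colon U(z)\ge c-10\ln n\ \text{ and }\ \varepsilon^2(z-z_0)\in D\}.
\]

\begin{lemma}\label{LEM:H}
The following statements hold.
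\begin{enumerate}[label=(\roman*)]
\item\label{H:c} $I\le10n\vol(H)$, \ $|c-\E_\mu U|\le n^{2/3}$, \ and \ $n/4\le c\le3n$.
\item\label{H:grad} $\|\nabla U\|\le4\sqrt n/\varepsilon$ on $H$.
\item\label{H:R} $\vol(H\setminus R)\le3n^{-10}\vol(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEM:H}]
Let $Z\sim\mu$. The identity $\E\ip{\nabla U(Z)}Z=n$, together with \eqref{eq:V}--\eqref{eq:small} and $\nabla q\in D$, gives $n/3\le\E U(Z)\le2n$. Hence $\mu\{U\le4n\}\ge1/2$, and by~\eqref{eq:level},
\[
\frac I2\le\me^{c-4n}\vol\{U\le4n\}+\int_0^{4n}\me^{c-t}\vol\{U\le t\}\,\dd t\le(4n+1)\vol(H).
\]
Thus $I\le10n\vol(H)$, and so
\begin{equation}\label{eq:compare}
\vol(S)\le10n\,\mu(S)\vol(H)\quad\text{for measurable }S\subseteq H.
\end{equation}
By~\eqref{eq:level} and~\eqref{eq:compare}, $\mu\{c-1<U\le c\}\ge1/(20n)$. Theorem~\ref{THM:tools}\ref{T:BM} now gives the rest of~\ref{H:c}. Taking $v=-\varepsilon^2\nabla U(z)/2$ in~\eqref{eq:smooth} and using $U\ge0$, we get $\|\nabla U\|^2\le4U/\varepsilon^2$. This proves~\ref{H:grad}.

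For~\ref{H:R}, we show that each of the three conditions fails on at most an $n^{-10}$ fraction of $H$. For $U\ge c-10\ln n$, this is~\eqref{eq:level}.

Next, let $Q_t\coloneqq\{z\colon\varepsilon^2(z-z_0)\in tD\}$. If $Z'\sim\mu_0$, then $\varepsilon\sqrt T(Z'-z_0)$ is subgaussian by Theorem~\ref{THM:tools}\ref{T:BE}. So $\mu_0(Q_{1/2})\ge1-n^{-100}$ by~\eqref{eq:subg}. The measures $\mu$ and $\mu_0$ are proportional on $Q_1$, so $\ln\mu(Q_1)-\ln\mu(Q_{1/2})\le2n^{-100}$. Since $\mu$ is log-concave, $\ln\mu(Q_t)$ is concave in $t$, and therefore $\mu(Q_{n^2}\setminus Q_1)\le4n^{-98}$. As $H\subseteq Q_{n^2}$ by~\eqref{eq:lin}, the required bound follows from~\eqref{eq:compare}.

Finally, \eqref{eq:smooth} gives $\me^{\ip{\nabla U(z)}v-U(z)}\le\me^{\varepsilon^{-2}\|v\|^2-U(z-v)}$. Integrating over $z$ shows that $\varepsilon\nabla U(Z)/\sqrt2$ is subgaussian. So $\|\nabla U(z)\|_K\le L/\varepsilon$ outside a set of $\mu$-measure at most $n^{-100}$. For $z\in H$ outside this set, $\|\nabla V(z)\|_K\le L/\varepsilon+T\varepsilon L\le2L/\varepsilon$. Then~\eqref{eq:V} gives $\|z\|_K\le c/n+2\varepsilon L$, so $z\in K^+$. We conclude by~\eqref{eq:compare} again.
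\end{proof}

We now define the random body. Fix a parameter $A$ with $1/\ln n\le A\le\ln\ln n$. Let $\gamma$ be the law of $\varepsilon G$, and let $\Pi$ be a Poisson process on $2D\times\R$ with intensity measure
\[
\nu(\dd a,\dd b)\coloneqq A\,\me^{-b}\,\gamma(\dd a)\,\dd b .
\]
The set of \emph{cuts} of a point $z$ is
\[
C(z)\coloneqq\big\{(a,b)\in2D\times\R\colon V(z)+T\big(\ip a{z-z_0}+b\big)>c\big\},
\]
and our body is
\[
K_\Pi\coloneqq\{z\in H\cap K^+\colon\Pi\cap C(z)=\emptyset\}.
\]
This set is compact and convex, because $V$ is convex. With probability at least $1-A\me^{-\sqrt n}$, every point of $\Pi$ has $b\le\sqrt n$. Since $V\le(1-\eta/3)c$ on $K^-$, in this case~\eqref{eq:small} gives
\begin{equation}\label{eq:sandwich}
K^-\subseteq K_\Pi\subseteq K^+ .
\end{equation}

For $z\in R$, the measure $\gamma_z(\dd a)\coloneqq\me^{\ip a{z-z_0}-q(z-z_0)}\gamma(\dd a)$ is the law of $\varepsilon^2(z-z_0)+\varepsilon G$. Thus $\gamma_z(2D)\ge1-n^{-100}$ by~\eqref{eq:subg}. Integrating over $b$, we obtain for all $z,z'\in R$ that
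\begin{equation}\label{eq:exact}
\nu\big(C(z)\cap C(z')\big)=A\int_{2D}\min\big\{\me^{(U(z)-c)/T}\dd\gamma_z,\ \me^{(U(z')-c)/T}\dd\gamma_{z'}\big\}.
\end{equation}
Since $\int\sqrt{\dd\gamma_z\,\dd\gamma_{z'}}=\exp(-\varepsilon^2\|z-z'\|^2/8)$, it follows that
\begin{equation}\label{eq:cuts}
(1-L^{-2})A\le\nu(C(z))\le A\quad\text{and}\quad\nu\big(C(z)\cap C(z')\big)\le A\,\me^{-\varepsilon^2\|z-z'\|^2/8}.
\end{equation}

Put $A'\coloneqq(1-2L^{-2})A$ and $w(t)\coloneqq-\ln(1-\me^{-t})$. Since $w(t)\ge\me^{-t}$, we have $|t\,w'(t)/w(t)|\le1+t$. Hence
\begin{equation}\label{eq:w}
\frac A{A'}\,w(A')\le\Big(1+\frac1{\ln n}\Big)w(A).
\end{equation}
The next lemma will produce uncovered points. The members of one family in it may overlap arbitrarily.

\begin{lemma}\label{LEM:hit}
Let $M\le n^2$ and $\Theta_1$ satisfy $M(A/A')\,w(A')\le\Theta_1\le\frac12n\ln n$. Let $(X,\sigma)$ be a probability space. For each $u\in X$, let $\mathcal F_u$ be a family of at most $M$ sets, depending measurably on $u$, each with $\nu$-measure in $[A',A]$. Write $C_u$ for their union, and suppose that
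\[
\sigma\big\{u'\colon\nu(C_u\cap C_{u'})>n^{-12}\big\}\le\me^{-\Theta_1-n}\quad\text{for every }u\in X.
\]
Then, with probability at least $1/(4\ln^2n)$, the set of $u$ such that $\Pi$ meets every member of $\mathcal F_u$ has positive $\sigma$-measure.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEM:hit}]
Give the points of $\Pi$ independent uniform arrival times in $[0,1]$. We use the change of measure formula for point processes (see~\cite[Chapter VIII]{Bre81}). If $f(\omega,t)\ge0$ is bounded and predictable, and vanishes for $\omega$ outside a fixed set of finite measure, then
\[
\mathcal L[f]\coloneqq\exp\Big(-\iint f\,\dd\nu\,\dd t\Big)\prod_{(\omega,t)\in\Pi}\big(1+f(\omega,t)\big)
\]
has mean $1$. Under the law with density $\mathcal L[f]$, points arrive with intensity $(1+f)\,\dd\nu\,\dd t$.

Let $\alpha(t)\coloneqq1/(\me^{A'(1-t)}-1)$, so that $\alpha'=A'\alpha(1+\alpha)$, and let $t_1\coloneqq1-n^{-5}$. Call a member of $\mathcal F_u$ \emph{empty} at time $t$ if no point has arrived in it before $t$. Let $f_u(\omega,t)\coloneqq\alpha(t)$ if $t\le t_1$ and $\omega$ lies in some empty member, and $f_u(\omega,t)\coloneqq0$ otherwise. Then $f_u\le n^6$. Put $\mathcal L_u\coloneqq\mathcal L[f_u]$, and let $\QQ_u$ be the law with density $\mathcal L_u$.

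Under $\QQ_u$, a given member is empty at time $t\le t_1$ with probability at most
\[
\exp\Big(-A'\int_0^t(1+\alpha)\Big)=\frac{\alpha(0)}{\alpha(t)}\le1-t .
\]
So $\Pi$ meets all members with $\QQ_u$-probability at least $1-n^{-3}$. Bounding the measure of the union of the empty members by the sum of their measures, we also get
\begin{align*}
\E_{\QQ_u}\ln\mathcal L_u&\le MA\int_0^1\frac{\alpha(0)}{\alpha}\big((1+\alpha)\ln(1+\alpha)-\alpha\big)\,\dd t\\
&=\frac{MA}{A'}\,\alpha(0)\int_{\alpha(0)}^\infty\Big(\frac{\ln(1+x)}{x^2}-\frac1{x(1+x)}\Big)\dd x
=\frac{MA}{A'}\ln(1+\alpha(0))\le\Theta_1,
\end{align*}
since $\ln(1+\alpha(0))=w(A')$. The negative part of $\ln\mathcal L_u$ has $\QQ_u$-mean at most $1$. So Markov's inequality gives $\QQ_u[\ln\mathcal L_u\le\Theta_1+n]\ge(n-1)/(\Theta_1+n)\ge1.5/\ln n$.

Let $\mathcal G_u$ be the event that $\ln\mathcal L_u\le\Theta_1+n$ and $\Pi$ meets all members of $\mathcal F_u$. Then $\mathcal Z\coloneqq\int\mathcal L_u\mathbf 1_{\mathcal G_u}\,\dd\sigma(u)$ has mean at least $1/\ln n$. The pairs $u,u'$ with $\nu(C_u\cap C_{u'})>n^{-12}$ contribute at most $\me^{\Theta_1+n}\me^{-\Theta_1-n}=1$ to $\E\mathcal Z^2$. For any other pair, $g\coloneqq f_u+f_{u'}+f_uf_{u'}$ satisfies
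\[
\mathcal L_u\mathcal L_{u'}=\mathcal L[g]\exp\Big(\iint f_uf_{u'}\,\dd\nu\,\dd t\Big)\le\me\,\mathcal L[g].
\]
Hence $\E\mathcal Z^2\le1+\me<4$, and $\PP[\mathcal Z>0]\ge(\E\mathcal Z)^2/\E\mathcal Z^2\ge1/(4\ln^2n)$.
\end{proof}

Both lower bounds will follow from the next result.

\begin{theorem}\label{THM:random}
Let $\Theta\coloneqq\frac12n\ln n-40n\ln(1/\varepsilon)$. With probability at least $1-1/n$, the inclusions~\eqref{eq:sandwich} hold and
\begin{equation}\label{eq:goal}
\vartheta(K_\Pi)\ge\frac{\Theta}{w(A)}\cdot\frac{\vol(K_\Pi)}{\vol(H)} .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{THM:random}]
Define
\[
\rho\coloneqq\varepsilon^7,\quad m\coloneqq\varepsilon^{17}n,\quad\ell\coloneqq\varepsilon^{35}n,\quad r\coloneqq\varepsilon^{37}\sqrt n,\quad M\coloneqq\Big(1+\frac2{\ln n}\Big)\frac{\Theta}{w(A)} .
\]
Note that $n^{3/4}\le\ell=o(m)$ and $M\le n^2$. By~\eqref{eq:smooth} and Lemma~\ref{LEM:H}\ref{H:grad},
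\[
H+rB\subseteq H^+\coloneqq\{U\le c+\ell\}.
\]
We shall look for uncovered points in many balls of radius $r$, whose centres are distributed as $\rho G$. Let $F(y)\coloneqq\E\,\me^{c-U(y+\rho G)}$, so that
\begin{equation}\label{eq:F}
\PP[y+\rho G\in H^+]\le\me^\ell F(y).
\end{equation}
The function $F/I$ is the log-concave density of $Z-\rho G$, where $Z\sim\mu$ is independent of $G$. Let $\mathfrak h$ be its entropy, and put
\[
J_0\coloneqq\me^{\mathfrak h}/I,\qquad J\coloneqq\lceil\me^{2m}J_0\rceil,\qquad\mathcal Y\coloneqq\{y\colon\me^{-m}\le J_0F(y)\le\me^m\}.
\]
The entropy $\mathfrak h$ is at least that of $\mu$, which equals $\E U(Z)-c+\ln I$. By Gibbs' inequality, it is at most $\E U(Z-\rho G)-c+\ln I$. So~\eqref{eq:smooth} and Lemma~\ref{LEM:H}\ref{H:c} give $-n^{2/3}\le\ln J_0\le\varepsilon^{12}n+n^{2/3}$. Consequently,
\begin{equation}\label{eq:J}
\me^m\le J\le\exp(2\varepsilon^{12}n)\quad\text{and}\quad F\le2\me^{3m}/J\ \text{ on }\mathcal Y.
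\end{equation}
By the definition of $\mathcal Y$ and Theorem~\ref{THM:tools}\ref{T:BM}, where $m^2/n=\ell/\varepsilon$, we have
\begin{equation}\label{eq:Y}
\vol(\mathcal Y)\le10n\,\me^{-m}J\vol(H)\quad\text{and}\quad\int_{\R^n\setminus\mathcal Y}F\le\me^{-3\ell}\vol(H).
\end{equation}
Also, $\mathcal Y\subseteq10nB$, since $F\ge\me^{-n}$ on $\mathcal Y$ while~\eqref{eq:lin} gives $F(y)\le\me^{4n-\|y\|/2}$.

A \emph{frame} $\xi=(\Gamma,x_1,\dots,x_J)$ consists of a coset $\Gamma$ of $n^{-3}\Z^n$ and points $x_j\in\R^n$. Given a frame and a set $Y\subseteq\mathcal Y\cap\Gamma$, define
\begin{align*}
Y_j&\coloneqq\{y\in Y\colon y+x_j\in H^+\},\\
X_j&\coloneqq\{u\in rB\colon(Y+x_j+u)\cap H\text{ has at most $M$ points, all of them regular}\},\\
\Sigma_j&\coloneqq\sum_{y\in Y_j}\ \sum_{k\ne j}\ \sum_{y'\in Y_k}\exp\big(-\varepsilon^2\|y+x_j-y'-x_k\|^2/16\big).
\end{align*}
Call the index $j$ \emph{good} if
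\[
|Y_j|\le\me^{2\ell},\qquad\vol(X_j)\ge\frac{\vol(rB)}{2\ln n}\qquad\text{and}\qquad\Sigma_j\le\me^{-3\ell}.
\]
Call $Y$ \emph{admissible} if $|Y|\le J/n^3$ and at least $J/(4\ln n)$ indices are good. None of these notions involves $\Pi$. Say that $j$ \emph{has a hole} if $(Y+x_j+u)\cap K_\Pi=\emptyset$ for some $u\in rB$. Say that $\Pi$ \emph{fails} on $\xi$ if, for some admissible $Y$, fewer than $J/(32L)$ indices have a hole.

\begin{claim}\label{CL:fail}
For every fixed frame $\xi$, the probability that $\Pi$ fails on $\xi$ is at most $\me^{-n}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CL:fail}]
Fix an admissible $Y$. Let $\Omega_k$ be the union of $C(z)$ over all regular $z\in Y_k+x_k+rB$. We first show that a good index shares few cuts with the other indices.

Let $z,z'\in R$. If $(a,b)\in C(z'')$ for some $z''\in R$ with $\|z''-z'\|\le2r$, then
\[
b>q(z''-z_0)-\ip a{z''-z_0}\ge q(z'-z_0)-\ip a{z'-z_0}-\ell,
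\]
because $\|a\|+\|\nabla q\|\le3\varepsilon L\sqrt n$. As in~\eqref{eq:cuts}, the pairs $(a,b)\in C(z)$ with this property have measure at most $A\exp(\ell-\varepsilon^2\|z-z'\|^2/8)$. Now let $j$ be good and let $z\in Y_j+x_j+rB$ be regular. Apply this bound with one regular point $z'$ from each ball $y'+x_k+rB$ that contains such a point, where $k\ne j$ and $y'\in Y_k$. Since $\max\{d-2r,0\}^2\ge d^2/2-4r^2$ for $d\ge0$, we get
\[
\nu\Big(C(z)\cap\bigcup_{k\ne j}\Omega_k\Big)\le A\,\me^{2\ell}\,\Sigma_j\le A\,\me^{-\ell}.
\]
Hence $C_j(z)\coloneqq C(z)\setminus\bigcup_{k\ne j}\Omega_k$ has measure in $[A',A]$.

We apply Lemma~\ref{LEM:hit} with the uniform measure $\sigma$ on $X_j$, the families
\[
\mathcal F_u\coloneqq\{C_j(z)\colon z\in(Y+x_j+u)\cap H\},
\]
and $\Theta_1\coloneqq\Theta+2n$. This value of $\Theta_1$ is allowed by~\eqref{eq:w}. Only elements of $Y_j$ contribute to these families. If $\nu(C_u\cap C_{u'})>n^{-12}$, then a member of $\mathcal F_u$ and a member of $\mathcal F_{u'}$ intersect in measure greater than $n^{-16}$. By~\eqref{eq:cuts}, $u'$ then lies within distance $\varepsilon^{-2}$ of $u+Y_j-Y_j$. The $\sigma$-measure of such $u'$ is at most
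\[
2\ln n\cdot\me^{4\ell}\,(\varepsilon^{39}\sqrt n)^{-n}\le\me^{-\Theta-3n}.
\]
So the event in the conclusion of Lemma~\ref{LEM:hit} has probability at least $1/(4\ln^2n)$, and it implies that $j$ has a hole.

These events, for different good $j$, depend on $\Pi$ in the disjoint sets $\Omega_j\setminus\bigcup_{k\ne j}\Omega_k$. Thus they are independent, and the expected number of them that occur is at least $J/(16L)$. By Chernoff's bound, fewer than $J/(32L)$ occur with probability at most $\me^{-J/(128L)}$. Since $|\mathcal Y\cap\Gamma|\le\me^{n^2}$, there are at most $\me^{2J/n}$ admissible sets. The union bound proves the claim.
\end{proof}

Next, we show that a thin covering makes $\Pi$ fail on many frames. Fix an outcome $\Pi$ that satisfies~\eqref{eq:sandwich} but not~\eqref{eq:goal}. Take the translates of a nearly optimal covering that meet a large cube of integer side, and repeat them periodically. This gives a periodic covering with fewer than $\Theta/(w(A)\vol(H))$ centres per unit volume. Divide the centres by $1+n^{-2}$ and round them to $n^{-3}\Z^n$. As $K_\Pi\supseteq K^-\supseteq B/5$, the resulting set $P$ still satisfies $P+K_\Pi=\R^n$. It is periodic with respect to an integer multiple of $\Z^n$, and its number $\lambda$ of points per unit volume satisfies
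\[
\lambda\vol(H)\le\Big(1+\frac2n\Big)\frac{\Theta}{w(A)}\le\Big(1-\frac{1.5}{\ln n}\Big)M\le n^2 .
\]

Let $O$ be uniform in a period cube of $P$. For every measurable $f\ge0$,
\begin{equation}\label{eq:mean}
\E\sum_{y\in O-P}f(y)=\lambda\int f .
\end{equation}
Let $x_1,\dots,x_J$ be independent copies of $\rho G$, independent of $O$. Put $\Gamma\coloneqq O+n^{-3}\Z^n$ and $Y\coloneqq(O-P)\cap\mathcal Y$. The coset $\Gamma$ is uniformly distributed, so the law of the frame $\xi=(\Gamma,x_1,\dots,x_J)$ depends on neither $P$ nor $\Pi$. By~\eqref{eq:Y} and~\eqref{eq:mean},
\begin{equation}\label{eq:sizeY}
\PP\big[\,|Y|>J/n^3\,\big]\le10n^6\me^{-m}.
\end{equation}

\begin{claim}\label{CL:sum}
For each $j$, with probability $1-o(1/n)$ we have $|Y_j|\le\me^{2\ell}$ and $\Sigma_j\le\me^{-3\ell}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CL:sum}]
By~\eqref{eq:level} and~\eqref{eq:mean}, $\E|Y_j|\le n^2\me^\ell$, which gives the first statement.

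Call $y,y'\in\mathcal Y$ \emph{neighbours} if $\|y-y'\|\le\varepsilon^4\sqrt n$, where we allow $y=y'$. We first show that neighbours satisfy
\begin{equation}\label{eq:nbr}
\PP\big[\,y+\rho G\in H^+\ \text{ and }\ U(y'+\rho G)>c+5m\,\big]\le\me^{\ell-m}F(y).
\end{equation}
Let $\pi$ be the probability measure with density $g\mapsto\me^{c-U(y+\rho g)}/F(y)$ with respect to the law of $G$. The function $\phi(g)\coloneqq U(y'+\rho g)-U(y+\rho g)$ has Lipschitz constant at most $2\varepsilon^{-2}\rho\|y-y'\|\le2\varepsilon^9\sqrt n\le\sqrt m$. So Theorem~\ref{THM:tools}\ref{T:BE} gives $\E_\pi\me^{\phi}\cdot\E_\pi\me^{-\phi}\le\me^m$. Since $\E_\pi\me^{-\phi}=F(y')/F(y)\ge\me^{-2m}$, we get $\pi\{\phi>4m\}\le\me^{-m}$. On the event in~\eqref{eq:nbr}, we have $\phi(G)>4m$ and $\me^{c-U(y+\rho G)}\ge\me^{-\ell}$. This proves~\eqref{eq:nbr}.

Call $y\in Y$ \emph{crowded} if it has more than $\me^{6m}$ neighbours in $Y$. If $Y_j$ contains a crowded point, then one of the following events occurs.
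\begin{itemize}
\item At least $\me^{6m}/2$ points $y'\in Y$ satisfy $U(y'+x_j)\le c+5m$. By~\eqref{eq:level} and~\eqref{eq:mean}, this has probability at most $2n^2\me^{-m}$.
\item For some $y\in Y_j$, at least half of its neighbours $y'\in Y$ satisfy $U(y'+x_j)>c+5m$. Given $O$, this has probability at most $2\me^{\ell-m}\sum_{y\in Y}F(y)$, by~\eqref{eq:nbr} and Markov's inequality. By~\eqref{eq:mean}, its overall probability is at most $2\me^{\ell-m}\lambda I\le20n^3\me^{\ell-m}$.
\end{itemize}
So, with probability $1-o(1/n)$, the set $Y_j$ has at most $\me^{2\ell}$ points and none is crowded. Condition on values of $O$ and $x_j$ for which this holds.

Consider the terms of $\Sigma_j$ in which $y$ and $y'$ are neighbours. There are at most $\me^{2\ell+6m}J$ triples $(y,k,y')$ with $y\in Y_j$, $k\ne j$, and $y'\in Y$ a neighbour of $y$. The point $x_k$ lies in any given ball of radius $\rho\sqrt n/5$ with probability at most $(\sqrt{\me}/5)^n\le\me^{-n}$. By~\eqref{eq:F} and~\eqref{eq:J}, we have $y'\in Y_k$ with probability at most $2\me^{\ell+3m}/J$. As $\varepsilon^2\rho^2n=m/\varepsilon$, the expected total of these terms is at most
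\[
\me^{2\ell+6m}J\Big(\me^{-n}+\frac{2\me^{\ell+3m}}J\,\me^{-m/(400\varepsilon)}\Big)\le\me^{-m}.
\]
Thus their total is at most $\me^{-4\ell}$ with probability $1-o(1/n)$.

For the other terms we need no conditioning. With probability $1-o(1/n)$, we have $|Y|\le J$ by~\eqref{eq:sizeY}, and $\|x_k\|\le2\rho\sqrt n$ for all $k$, since $\PP[\|G\|>2\sqrt n]\le\me^{-n/2}$. Then these terms have $\|y+x_j-y'-x_k\|\ge\varepsilon^4\sqrt n/2$. By~\eqref{eq:J}, their total is at most $J^3\exp(-\varepsilon^{10}n/64)\le\me^{-4\ell}$. The claim follows.
\end{proof}

\begin{claim}\label{CL:cover}
With probability at least $1/(4\ln n)$ over $\xi$, the fixed outcome $\Pi$ fails on $\xi$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CL:cover}]
By~\eqref{eq:mean}, Lemma~\ref{LEM:H}\ref{H:R} and Markov's inequality, each $u\in rB$ belongs to $X_j$ with probability at least $1.5/\ln n-3n^{-8}$. So $\vol(X_j)\ge\vol(rB)/(2\ln n)$ with probability at least $0.9/\ln n$. By Claim~\ref{CL:sum}, each $j$ is good with probability at least $0.8/\ln n$. Together with~\eqref{eq:sizeY}, this shows that $Y$ is admissible with probability at least $1/(2\ln n)$.

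Call $j$ \emph{spoilt} if $y+x_j\in H^+$ for some $y\in(O-P)\setminus\mathcal Y$. By~\eqref{eq:F}, \eqref{eq:Y} and~\eqref{eq:mean}, this has probability at most $n^2\me^{-2\ell}$. So, with probability $1-o(1/n)$, fewer than $J/(32L)$ indices are spoilt.

For every $u\in rB$, the point $O+x_j+u$ lies in $P+K_\Pi$. That is, $y+x_j+u\in K_\Pi$ for some $y\in O-P$, and then $y+x_j\in H^+$. Hence every index with a hole is spoilt, which proves the claim.
\end{proof}

Now let $\Pi$ and $\xi$ be random and independent. By Claim~\ref{CL:fail}, Fubini's theorem and Markov's inequality, the outcomes $\Pi$ that satisfy the conclusion of Claim~\ref{CL:cover} have probability at most $4\me^{-n}\ln n$. Since~\eqref{eq:sandwich} fails with probability at most $A\me^{-\sqrt n}$, Theorem~\ref{THM:random} follows.
\end{proof}

By~\eqref{eq:cuts}, we have $\E\vol(K_\Pi)\ge\me^{-A}\vol(R)$, while always $\vol(K_\Pi)\le\vol(H)$. As $\me^{-A}\ge1/\ln n$, Lemma~\ref{LEM:H}\ref{H:R} gives
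\begin{equation}\label{eq:volume}
\PP\Big[\vol(K_\Pi)\ge\Big(1-\frac1{\ln n}\Big)\me^{-A}\vol(H)\Big]\ge\frac1{2\ln^2n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
Take $A\coloneqq\ln\ln n$. To prepare for the upper bound, let $v$ be uniform in $\varepsilon^2B$. We estimate the expected volume, over $\Pi$ and $v$, of the set of $z\in K_\Pi$ with $z+v\notin K_\Pi$.

For $z\in H$, Lemma~\ref{LEM:H}\ref{H:grad} gives $\E|\ip{\nabla U(z)}v|\le4\varepsilon$. So by~\eqref{eq:smooth}, we have $U(z+v)>c+\sqrt\varepsilon$ with probability at most $5\sqrt\varepsilon$. By~\eqref{eq:level}, the points $z$ with $c<U(z+v)\le c+\sqrt\varepsilon$ have volume at most $2\sqrt\varepsilon\vol(H)$. Those with $z$ or $z+v$ in $H\setminus R$ have volume at most $6n^{-10}\vol(H)$. If both $z$ and $z+v$ are regular, then $\gamma_z$ and $\gamma_{z+v}$ are at total variation distance at most $\varepsilon^3$, and~\eqref{eq:exact} gives $\nu(C(z+v)\setminus C(z))\le AL^{-2}$. So the expected volume is at most
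\[
\big(7\sqrt\varepsilon+6n^{-10}+AL^{-2}\big)\vol(H)\le\vol(H)/\ln^5n .
\]
By Markov's inequality, with probability at least $1-4/\ln^3n$ over $\Pi$,
\begin{equation}\label{eq:shift}
\E_v\vol\big(K_\Pi\setminus(K_\Pi+v)\big)\le\frac{\vol(H)}{4\ln^2n}.
\end{equation}

Hence some outcome $\Pi$ satisfies~\eqref{eq:sandwich}, \eqref{eq:goal}, \eqref{eq:shift} and the event in~\eqref{eq:volume}. Let $K'$ be the image of $K_\Pi$ under the dilation that takes $K^-$ to $K$. Then $K\subseteq K'\subseteq(1+\eta)K$. Since $\me^{-A}/w(A)\ge1-1/\ln n$, we have
\[
\vartheta(K')\ge\Big(1-\frac2{\ln n}\Big)\Theta\ge\frac{n\ln n}2-40n\ln\frac1\eta-O(n\ln\ln n).
\]
Also, $\vol(K_\Pi)\ge\vol(H)/(2\ln n)$, so by~\eqref{eq:shift} Lemma~\ref{LEM:upper} applies to $K_\Pi$ with $s=\varepsilon^2$. We have $K_\Pi\subseteq4K$, and $\vol(K)\le(2\pi\me)^{n/2}$ because the Gaussian has the largest entropy among isotropic distributions. Therefore
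\[
\ln\frac{\vol(K_\Pi)}{\vol(\varepsilon^2B)}\le\frac{n\ln n}2+2n\ln\frac1\eta+O(n\ln\ln n),
\]
which gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:volume}]
Let $K$ be the isotropic ball. Take $\eta\coloneqq1/\ln n$ and $A\coloneqq-\ln(1-\delta)$, so that $w(A)=\ln(1/\delta)$. The function that $z_0$ maximises is even and log-concave, so we may take $z_0=0$. Then $U$ is radial and $H$ is a ball centred at the origin.

By Theorem~\ref{THM:random} and~\eqref{eq:volume}, some outcome satisfies $K^-\subseteq K_\Pi\subseteq H$,
\[
\frac{\vol(K_\Pi)}{\vol(H)}\ge\Big(1-\frac1{\ln n}\Big)(1-\delta)\ge1-2\delta
\quad\text{and}\quad
\vartheta(K_\Pi)\ge\frac{1-\delta-o(1)}{2\ln(1/\delta)}\,n\ln n .
\]
By Lemma~\ref{LEM:H}\ref{H:R}, the ball $K^+$ contains at least half of the volume of $H$. So $K^-\supseteq(1-o(1))H$. Rescaling $H$ to $B$ completes the proof.
\end{proof}

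\end{document}
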